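\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\K}{\mathcal K}
\newcommand{\dbar}{\bar\partial}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\newtheorem{conj}[prop]{Conjecture}

\title{An effective partial $C^0$ estimate for polarized K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the partial $C^0$ estimate with computable constants and with no noncollapsing assumption. Consider a polarized K\"ahler $n$-manifold with a lower bound on the Ricci curvature, or only a Kato bound on its negative part. We show that the Bergman function satisfies $\rho_k(x)\ge c(n)k^n$ for some $k$ bounded by a power of the inverse volume of the unit ball at $x$. The proof uses no compactness argument. As applications, we obtain an effective Kodaira embedding and show that noncollapsed limits under a Kato bound are normal projective varieties. The results apply to the K\"ahler-Ricci flow on every Fano manifold.
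\end{abstract}

\tableofcontents

\section{Introduction}

The partial $C^0$ estimate is the step which turns a metric limit of K\"ahler manifolds into an algebraic one. We prove an effective form of it which remains valid under collapsing.

Let $(M,L,\omega)$ be a polarized K\"ahler $n$-manifold. That is, $M$ is compact and connected, and $L$ is a Hermitian holomorphic line bundle whose curvature is the K\"ahler form $\omega\in2\pi c_1(L)$. Let $g$ be the Riemannian metric, and put
\begin{equation}
\rho_k(x)\,=\,\sum_a|s_a|^2(x),
\end{equation}
where $\{s_a\}$ is an $L^2$-orthonormal basis of $H^0(M,L^k)$. The problem is to bound $\rho_k$ from below without control of the full curvature tensor. It goes back to the following conjecture.

\begin{conj}[Tian \cite{Ti90b}]\label{conj}
For each $\epsilon>0$ there are $k$ and $b>0$, depending only on $n$ and $\epsilon$, such that $\rho_k\ge b$ whenever $L=K_M^{-1}$ and $\Ric\ge\epsilon g$.
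\end{conj}

We recall what is known. Tian \cite{Ti90a} treated K\"ahler-Einstein surfaces. Donaldson-Sun \cite{DS} proved the estimate for noncollapsed polarized manifolds with bounded Ricci curvature, and its conic version is the key to the proofs of the Yau-Tian-Donaldson conjecture in \cite{CDS,Ti15}. Tian-Zhang \cite{TZ} obtained it along the K\"ahler-Ricci flow on a Fano manifold, assuming that the Ricci curvature is bounded in $L^p$ for some $p>n$. Chen-Wang \cite{CW20} removed this assumption and proved Conjecture \ref{conj}; see also \cite{Sz,WZ}. Liu-Sz\'ekelyhidi \cite{LS1} treated all noncollapsed polarized manifolds with a lower Ricci bound, and K. Zhang \cite{KZ} refined their result to a bound of order $k^n$. For recent related work see \cite{Ka,ZZ}.

These proofs pass to a Gromov-Hausdorff limit and use its tangent cones. They therefore give no value for $k$ or $b$, and no information on what happens as the volume of a unit ball tends to zero. Our aim is to settle both points.

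We use a weak curvature hypothesis. Let $V\ge0$ be the smallest function with $\Ric\ge-Vg$, let $H$ be the heat kernel of $g$, and define the Kato constant
\begin{equation}
\K_T\,=\,\sup_{x\in M}\int_0^T\!\!\int_MH(t,x,y)V(y)\,dv(y)\,dt .
\end{equation}
Our main theorem is the following.

\begin{theo}\label{main}
There are computable constants $\kappa=\kappa(n)>0$ and $C=C(n)$ with the following property. Let $(M,L,\omega)$ be polarized with $\K_1\le\kappa$, let $x\in M$, and put $v=\min\{\vol B(x,1),\frac12\}$. Then there are a positive integer $\ell\le C/v$ and a union $E$ of at most $C\log(1/v)$ intervals of the form $[s,2s]$ such that
\begin{equation}\label{twosided}
C^{-1}\,\le\,\rho_k(x)\,\vol B(x,k^{-1/2})\,\le\,C
\end{equation}
for every positive multiple $k$ of $\ell$ outside $E$. In particular,
\begin{equation}\label{poly}
\rho_k(x)\,\ge\,C^{-1}k^n\qquad\mbox{for some }1\le k\le v^{-C}.
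\end{equation}
\end{theo}

There is no hypothesis on the volume or the diameter, and the constant in (\ref{twosided}) depends only on the dimension. On flat tori the first $k$ satisfying (\ref{twosided}) can be as large as $c/v$; see Remark \ref{torus}. So a power of $1/v$ is unavoidable. We do not know the best exponent, and we have not evaluated the constants numerically.

\begin{rema}\label{scaling}
If $\K_T\le\kappa$, the theorem applies to $(M,L^a,a\omega)$ with $a=\lceil1/T\rceil$. When $\Ric\ge-g$ we have $\K_T\le T$. The class studied in \cite[Section 2]{TZ} is also covered. There $\|V\|_{L^p}$ is bounded for some $p>n$ and balls are uniformly noncollapsed. The heat kernel bound of \cite[Section 2.2]{TZ} and H\"older's inequality then give $\K_T\le AT^{1-n/p}$, with $A$ depending only on these bounds.
\end{rema}

\begin{coro}\label{lower}
The conclusions of Theorem \ref{main} hold whenever $\Ric\ge-g$. If $\Ric\ge\epsilon g$ with $0<\epsilon\le1$, then for each $x$ there is $k\le(2/\epsilon)^{C(n)}$ with $\rho_k(x)\ge k^n/C(n)$.
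\end{coro}

The first statement follows from Remark \ref{scaling} and volume comparison. For the second, $\vol M\ge(2\pi)^n/n!$, so the theorems of Myers and Bishop-Gromov give $v\ge c(n)\epsilon^n$.

The proof of Theorem \ref{main} follows the peak section method of Tian \cite{Ti90c} and Donaldson-Sun \cite{DS}. Two arguments replace the use of tangent cones. First, Fourier analysis of the heat kernel on the circle bundle of $L$ trivializes a power $L^\ell$ near $x$, with a bounded connection form. This takes the place of the holonomy argument in \cite{DS}. Second, the entropy formula of Perelman and Ni \cite{Ni} shows that $-\log H$ is almost a multiple of a K\"ahler potential at all but $C\log(1/v)$ dyadic scales. A weighted Bochner formula then produces an almost holomorphic section whose squared norm is a power of $H$. We also use the combination of two Weitzenb\"ock formulas from \cite[Lemma 5.3]{TZ}. Weights which are convex only in an integral sense were used earlier in \cite{LS2}.

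When the volume of unit balls is bounded below everywhere, a single power of $L$ serves all points. This gives Conjecture \ref{conj} with computable $k$ and $b$.

\begin{theo}\label{embed}
Suppose $\K_1\le\kappa$ and $\vol B(x,1)\ge v$ for all $x\in M$, where $0<v\le\frac12$. There is an integer $k_0=k_0(n,v)\le e^{C/v}$ such that
\begin{equation}\label{uniform}
\exp(-v^{-C})\,k^n\,\le\,\rho_k\,\le\,Cv^{-1}k^n
\end{equation}
for all positive multiples $k$ of $k_0$, where $C=C(n)$. If moreover $\vol M\le D$, then an orthonormal basis of $H^0(M,L^{(n+1)k_0})$ defines an embedding $\Phi:M\to\mathbb CP^N$ with $N\le A$ and
\begin{equation}\label{distance}
\exp\big(-A\,d(x,y)^{-2}\big)\,\le\,d_{FS}(\Phi(x),\Phi(y))\,\le\,A\,d(x,y).
\end{equation}
The constant $A$ is computable from $n,v,D$.
\end{theo}

The next result extends the projectivity theorems of \cite{DS,LS1,TZ} to Kato bounds.

\begin{theo}\label{normal}
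Any Gromov-Hausdorff limit of polarized manifolds satisfying the hypotheses of Theorem \ref{embed}, with fixed $n,v,D$, is homeomorphic to a normal projective variety.
\end{theo}

Finally, we check in Section 6 that the Kato bound holds along the K\"ahler-Ricci flow.

\begin{coro}\label{flow}
Let $g(t)$ be the normalized K\"ahler-Ricci flow in $2\pi c_1(M)$ on a Fano manifold, and let $L=K_M^{-1}$. There are $k_0$ and $A$ such that $A^{-1}k^n\le\rho_k\le Ak^n$ for all $t\ge0$ and all positive multiples $k$ of $k_0$. Every Gromov-Hausdorff limit of the metrics $g(t)$ is homeomorphic to a normal projective variety.
\end{coro}

The last assertion is known \cite{CW20}. Our proof needs neither the $L^p$ hypothesis of \cite{TZ} nor a regularity theory for the limit, and $k_0,A$ are computable from the a priori bounds recalled in Section 6.

\section{Manifolds with a Kato bound on the Ricci curvature}

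The letters $C$ and $c$ denote positive computable constants which depend only on the dimension and may change from line to line. We write $\Delta$ for the Riemannian Laplacian, $\fint$ for an average, and $\|\cdot\|$ for the $L^2$ norm.

\subsection{Preliminary results}

In this subsection and the next, $(M,g)$ is a closed connected Riemannian manifold of real dimension $m\ge2$ with $\K_T\le\frac1{16m}$. The following facts are known. Part (c) is the Li-Yau inequality under a Kato bound \cite{Ro,Ca}. Parts (a) and (b) follow from it by the standard quantitative arguments; see \cite{Ca,CMT,SC}.

\begin{prop}\label{known}
There is $\mu=\mu(m)>1$ such that the following hold for $0<r\le\sqrt T$ and $0<t\le T$.
\begin{itemize}
\item[(a)] The ball $B=B(x,r)$ satisfies $\vol B\le C\vol B(x,r/2)$, and for $\zeta$ compactly supported in $B$,
$$\Big(\fint_B|\zeta|^{2\mu}\Big)^{1/\mu}\le C\fint_B(r^2|\nabla\zeta|^2+\zeta^2).$$
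\item[(b)] With $d=d(x,y)$,
$$\frac{c\,e^{-Cd^2/t}}{\vol B(x,\sqrt t)}\,\le\,H(t,x,y)\,\le\,\frac{C\,e^{-cd^2/t}}{\vol B(x,\sqrt t)},$$
and $t|\partial_tH|$ satisfies the same upper bound.
\item[(c)] $t|\nabla H|^2/H\le C(H+t|\partial_tH|)$.
\end{itemize}
\end{prop}

Comparing the upper bounds at time $t$ with the lower bound at a later time, we find $C_0=C_0(m)\ge1$ such that
\begin{equation}\label{dominate}
\Big(1+\frac{d^2}t\Big)H+\sqrt t\,|\nabla H|+t\frac{|\nabla H|^2}H\,\le\,C\,H(C_0t,x,y),\qquad t\le T/C_0.
\end{equation}
We also recall that the Kato constant controls $V$ as a quadratic form.

\begin{lemm}\label{form}
For every Lipschitz function $\zeta$,
$$\int V\zeta^2\,\le\,4\K_1\int(|\nabla\zeta|^2+\zeta^2).$$
\end{lemm}
\begin{proof}
Assume $\K_1>0$. The function $\varphi=\int_0^\infty e^{-t}e^{t\Delta}V\,dt$ solves $\varphi-\Delta\varphi=V$, and $0\le\varphi\le\K_1\sum_{j\ge0}e^{-j}\le2\K_1$. Hence $\psi=\varphi+2\K_1$ satisfies $V\le4\K_1(1-\Delta\psi/\psi)$. Multiply by $\zeta^2$ and use $-\int\zeta^2\Delta\psi/\psi\le\int|\nabla\zeta|^2$.
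\end{proof}

\subsection{Entropy estimate}

Fix $x\in M$ and put
$$f=-\log H(t,x,\cdot),\qquad d\nu_t=e^{-f}dv,\qquad S=\nabla^2f-\frac g{2t},$$
$$\varepsilon(t)^2=t^2\int|S|^2d\nu_t,\qquad\theta(r)=r^{-m}\vol B(x,r).$$
By (\ref{dominate}), for $t\le T/C_0$,
\begin{equation}\label{moments}
\int\Big(t|\nabla f|^2+\frac{d(x,\cdot)^2}t\Big)d\nu_t\,\le\,C.
\end{equation}

\begin{lemm}\label{entropy}
For $0<s\le r\le\sqrt T$ we have $\theta(r)\le C\theta(s)$ and $\theta(r)\le C$. Moreover,
\begin{equation}\label{budget}
2\int_0^{T/C_0}\varepsilon(t)^2\,\frac{dt}t\,\le\,C-\log\theta(\sqrt T).
\end{equation}
\end{lemm}
\begin{proof}
Let $\mathcal W(t)=\int(t|\nabla f|^2+f)d\nu_t-\frac m2\log t$, for $t\le T/C_0$. Proposition \ref{known}(b) and (\ref{moments}) give $|\mathcal W(t)-\log\theta(\sqrt t)|\le C$. By Ni's formula \cite{Ni} and (\ref{dominate}),
$$\mathcal W'(t)=-2t\int\big(|S|^2+\Ric(\nabla f,\nabla f)\big)d\nu_t\le-\frac{2\varepsilon(t)^2}t+C\int VH(C_0t,x,\cdot).$$
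The integral of the last term over $(0,T/C_0)$ is at most $C\K_T\le C$. Thus, for $s\le r\le\sqrt{T/C_0}$,
$$\log\theta(r)+2\int_{s^2}^{r^2}\varepsilon(t)^2\frac{dt}t\,\le\,\log\theta(s)+C.$$
As $s\to0$, $\theta(s)$ tends to the volume of the Euclidean unit ball. The remaining radii are covered by volume doubling.
\end{proof}

Volume bounds of this kind under a Kato condition also appear in \cite{CMT}.

\subsection{Circle bundles}

From now on $(M,L,\omega)$ is polarized and
$$\K_1\,\le\,\kappa\,\le\,(10n)^{-2}.$$
We will decrease $\kappa$ once more in Section 4. The constants above are not affected by this.

Let $\pi:\Sigma\to M$ be the unit circle bundle of $L^{-1}$. Give it the metric $\pi^*g+\vartheta^2$, where $\vartheta$ is the connection form and the fibres have length $2\pi$. Sections of $L^k$ are the functions $F$ on $\Sigma$ with $F(e^{i\phi}p)=e^{ik\phi}F(p)$. On them the Laplacian of $\Sigma$ acts as $-\nabla^*\nabla-k^2$. In particular, the heat kernel $P$ of $\Sigma$ satisfies
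\begin{equation}\label{project}
\int_0^{2\pi}P(t,p,e^{i\phi}p')\,d\phi\,=\,H(t,\pi p,\pi p').
\end{equation}
Since $\omega$ is parallel, the Ricci tensor of $\Sigma$ has no mixed terms. It equals $\Ric-\frac12g$ horizontally and $\frac n2$ vertically. By (\ref{project}), the Kato constant of $\Sigma$ at time $T$ is at most $\K_T+T/2$. Hence Proposition \ref{known}, (\ref{dominate}) and Lemma \ref{entropy} apply to $\Sigma$, with $m=2n+1$ and $T=(10n)^{-2}$.

\begin{lemm}\label{gradient}
There is $\tau=\tau(n)\in(0,\frac12]$ such that for $k\ge1$, $s\in H^0(M,L^k)$ and $y\in M$,
\begin{equation}\label{mean}
|s|(y)+k^{-1/2}|\nabla s|(y)\,\le\,C\int H(\tau/k,y,\cdot)|s|\,\le\,\frac{C\|s\|}{\vol B(y,k^{-1/2})^{1/2}}.
\end{equation}
\end{lemm}
\begin{proof}
Replacing $(L,\omega)$ by $(L^k,k\omega)$ does not increase $\K_1$, so we may assume $k=1$. Then $\nabla^*\nabla s=ns$, and the corresponding function on $\Sigma$ satisfies $F=e^{(n+1)t}e^{t\Delta}F$. Take $t=t(n)$ small, and apply (\ref{dominate}) on $\Sigma$ and then (\ref{project}). This gives the first inequality. The second follows from $\|H(\tau,y,\cdot)\|^2=H(2\tau,y,y)$.
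\end{proof}

This lemma gives the upper bounds in (\ref{twosided}) and, with Lemma \ref{entropy}, in (\ref{uniform}).

\subsection{$L^2$ estimate}

Let $\Pi$ denote the orthogonal projection onto holomorphic sections.

\begin{lemm}\label{gap}
For $k\ge1$ and $q\ge1$, the $\dbar$-Laplacian on $L^k$-valued $(0,q)$-forms satisfies $\Box\ge k/4$. Hence every $\dbar$-closed form $\alpha$ of this type equals $\dbar u$ with $\|u\|^2\le4k^{-1}\|\alpha\|^2$. For every Lipschitz section $s$ of $L^k$,
\begin{equation}\label{hormander}
\|s-\Pi s\|^2\,\le\,4k^{-1}\|\dbar s\|^2.
\end{equation}
\end{lemm}
\begin{proof}
We argue as in \cite[Lemma 5.3]{TZ}. The two Weitzenb\"ock formulas read
$$\Box=(\nabla^{0,1})^*\nabla^{0,1}+qk+\Ric_q,\qquad\Box=(\nabla^{1,0})^*\nabla^{1,0}-(n-q)k,$$
where $\Ric_q\ge-qV$ is the Ricci tensor acting as a derivation. Adding them with weights $1-\frac1{2n}$ and $\frac1{2n}$ gives
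$$\int\langle\Box\alpha,\alpha\rangle\,\ge\,\frac1{2n}\|\nabla\alpha\|^2+\frac k2\|\alpha\|^2-n\int V|\alpha|^2.$$
Apply Lemma \ref{form} to $|\alpha|$. Since $4n\kappa\le\min\{\frac1{2n},\frac14\}$, the right side is at least $\frac k4\|\alpha\|^2$. The other statements follow by Hodge theory.
\end{proof}

\section{Local triviality of a power of $L$}

In this section and the next, $x$ and $v$ are as in Theorem \ref{main}. We show that a power of $L$ of order at most $C/v$ has almost no holonomy near $x$.

\begin{prop}\label{trivial}
There are a positive integer $\ell\le C/v$ and a smooth unit section $\sigma$ of $L^\ell$ on $B(x,r_0)$, where $r_0=cv$, such that
\begin{equation}
\nabla\sigma=-i\ell\,\gamma\otimes\sigma,\qquad d\gamma=\omega,\qquad|\gamma|\le C/r_0,
\end{equation}
for a real $1$-form $\gamma$.
\end{prop}
\begin{proof}
Fix $p\in\Sigma$ over $x$. Let $r>0$ be small, to be chosen, and put $t=r^2$. Define
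$$F_k(p')=\int_0^{2\pi}P(t,p,e^{i\phi}p')e^{-ik\phi}d\phi,\qquad q(\phi)=P(t,p,e^{i\phi}p).$$
Then $F_k$ is a section of $L^k$, and $F_k(p)$ is the $k$-th Fourier coefficient $\hat q(k)$ of the even function $q$. This coefficient is $e^{-k^2t}$ times the diagonal value at $x$ of the heat kernel of $\nabla^*\nabla$ on $L^k$. By Kato's inequality for heat kernels \cite{HSU}, the numbers $\mu_k=\hat q(k)/\hat q(0)$ satisfy
\begin{equation}\label{diamagnetic}
0\le\mu_k\le e^{-k^2t},\qquad\mu_{-k}=\mu_k.
\end{equation}

Write $b_M=\vol B(x,r)$ and $b_\Sigma=\vol B_\Sigma(p,r)$. By Proposition \ref{known}(b), $q(0)$ is comparable to $1/b_\Sigma$, and $\hat q(0)=H(t,x,x)$ is comparable to $1/b_M$. Consider
$$\Gamma=\{\phi:\ d(p,e^{i\phi}p)<2r\}.$$
If $p'$ and $e^{i\phi}p'$ both lie in $B_\Sigma(p,r)$, then $\phi\in\Gamma$, because the circle acts by isometries. So each fibre meets $B_\Sigma(p,r)$ in a set of length at most $|\Gamma|$, and $b_\Sigma\le|\Gamma|\,b_M$. On $\Gamma$ we have $q\ge c/b_\Sigma$. Therefore
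$$\int_0^{2\pi}q^2\,\ge\,\frac{c|\Gamma|}{b_\Sigma^2}\,\ge\,\frac c{b_\Sigma b_M}\,\ge\,c\,q(0)\hat q(0).$$
By Parseval's identity and Fourier inversion, this says that
\begin{equation}\label{spectrum}
\sum_{k\in\mathbb Z}\mu_k^2\,\ge\,c_1\sum_{k\in\mathbb Z}\mu_k
\end{equation}
for some $c_1=c_1(n)>0$. On the other hand, Lemma \ref{entropy} gives $b_M\ge cvr^{2n}$ and $b_\Sigma\le Cr^{2n+1}$. Hence
$$\sum_k\mu_k\,=\,\frac{2\pi q(0)}{\hat q(0)}\,\ge\,\frac{c\,b_M}{b_\Sigma}\,\ge\,\frac{cv}r.$$
Choose $r=c_2v$, with $c_2(n)$ so small that this sum is at least $2/c_1$. As $\mu_0=1$, (\ref{spectrum}) yields $\sum_{k\ne0}\mu_k^2\ge\frac{c_1}2\sum_k\mu_k$. So $\mu_\ell\ge c_1/2$ for some $\ell\ge1$, and (\ref{diamagnetic}) forces $\ell\le C/r$.

By (\ref{dominate}) on $\Sigma$ and (\ref{project}), we have $|\nabla F_\ell|\le C/(rb_M)$ everywhere. Also $|F_\ell|(x)\ge c/b_M$. Thus $|F_\ell|\ge c/b_M$ on a ball $B(x,cr)$, and $\sigma=F_\ell/|F_\ell|$ satisfies $|\nabla\sigma|\le C/r$ there. This bounds $\gamma$. The identity $d\gamma=\omega$ expresses that $L^\ell$ has curvature $\ell\omega$.
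\end{proof}

We may decrease $c$ so that $r_0^2\le1/C_0$, where $C_0$ is the constant of (\ref{dominate}) for $M$.

\section{Proof of Theorem \ref{main}}

Write $B_r=B(x,r)$ and $d^c=i(\dbar-\partial)$, and keep the notation of Section 2.2. The $1$-form $d^cf$ is dual to $J\nabla f$, so it is coclosed and orthogonal to $df$. Moreover,
\begin{equation}\label{potential}
|t\,dd^cf-\omega|\,\le\,Ct|S|.
\end{equation}
We will show that at most scales $\gamma$ is close to $t\,d^cf$ modulo exact forms. For $r\le r_0$, define the scale invariant quantity
$$a(r)\,=\,\frac1r\,\inf_w\Big(\fint_{B_r}|\gamma-dw|^2\Big)^{1/2},$$
where $w$ ranges over smooth real functions on $B_r$.

\subsection{An approximate Poincar\'e lemma}

\begin{prop}\label{poincare}
For $\delta\in(0,1)$ there are $R\ge8/\delta$ and $\varepsilon_0,\kappa_0>0$, computable from $n$ and $\delta$, with the following property. Suppose that $\K_1\le\kappa_0$, that $Rr\le r_0$, and that $\varepsilon(t)\le\varepsilon_0$ for some $t\in[r^2/2,r^2]$. Then there is a smooth real function $w$ on $B_{Rr}$ with
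\begin{equation}\label{close}
\int_{B_{Rr/4}}|\gamma-dw-t\,d^cf|^2d\nu_t\,\le\,\delta^2r^2\big(1+a(Rr)\big)^2.
\end{equation}
We may take $R$ to be a power of $2$.
\end{prop}
\begin{proof}
Multiply $g$, $\gamma$ and $t$ by $r^{-2}$. Then $r=1$ and $t\in[\frac12,1]$, and the inequality of Lemma \ref{form} remains valid. Write $a=a(R)$, $\nu=\nu_t$ and $\varepsilon=\varepsilon(t)$. Constants $C_R$ may depend on $n$ and $R$. By Proposition \ref{known} and (\ref{dominate}),
\begin{equation}\label{onball}
C_R^{-1}\le e^{-f}\vol B_1\le C,\qquad|\nabla f|\le C_R\qquad\mbox{on }B_R.
\end{equation}

Let $\xi=\gamma-dw$ minimize $\int_{B_R}|\gamma-dw|^2d\nu$. Then $w$ is smooth by elliptic regularity, and
$$d\xi=\omega,\qquad d_f^*\xi:=d^*\xi+\langle df,\xi\rangle=0.$$
Since $\vol B_R\le CR^{2n}\vol B_1$ by Lemma \ref{entropy}, we have $\int_{B_R}|\xi|^2d\nu\le CR^{2n+2}a^2$. Put $\beta=\xi-t\,d^cf$. By (\ref{moments}) and (\ref{potential}),
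\begin{equation}\label{beta}
d_f^*\beta=0,\qquad|d\beta|\le C|S|,\qquad\int_{B_R}|\beta|^2d\nu\le CR^{2n+2}(1+a)^2.
\end{equation}

\emph{Step 1: an $L^4$ bound.} Let $U=(1+|\xi|^2)^{1/2}$. Then $|\nabla U|\le|\nabla\xi|$ and $|d\xi|+|d^*\xi|\le C_RU$. Pair the identity $(dd^*+d^*d)\xi=\nabla^*\nabla\xi+\Ric(\xi)$ with $\varphi\xi$, where $\varphi\ge0$ has compact support in $B_R$. This gives
$$\int\big(\varphi|\nabla U|^2+U\langle\nabla\varphi,\nabla U\rangle\big)\,\le\,\int V\varphi U^2+C_R\int(\varphi+|\nabla\varphi|)U^2.$$
Take $\varphi=\eta^2U^{2b-2}$, with $\eta$ a cut-off function and $1\le b\le2$. The left integrand contains $(2b-1)b^{-2}\eta^2|\nabla U^b|^2$, and $(2b-1)b^{-2}\ge\frac34$. The Cauchy-Schwarz inequality gives
$$\frac12\int\eta^2|\nabla U^b|^2\,\le\,\int V\eta^2U^{2b}+C_R\int(\eta^2+|\nabla\eta|^2)U^{2b}.$$
Lemma \ref{form} absorbs the term containing $V$. The Sobolev inequality then raises the exponent from $2b$ to $2b\mu$ on a smaller ball. After a number of steps depending only on $n$, we reach
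$$\Big(\fint_{B_{R/2}}U^4\Big)^{1/2}\le C_R\fint_{B_R}U^2.$$
By (\ref{onball}) it follows that
\begin{equation}\label{L4}
\Big(\int_{B_{R/2}}|\beta|^4d\nu\Big)^{1/2}\,\le\,C_R(1+a)^2.
\end{equation}

\emph{Step 2: the weighted Bochner formula.} Let $\zeta=(1-2d(x,\cdot)/R)_+^{n+2}$ and $\beta'=\zeta\beta$. We have
\begin{equation}\label{bochner}
\int\big(|\nabla\beta'|^2+(\Ric+\nabla^2f)(\beta',\beta')\big)d\nu=\int\big(|d\beta'|^2+|d_f^*\beta'|^2\big)d\nu.
\end{equation}
Applying Lemma \ref{form} to $|\beta'|e^{-f/2}$ gives
$$\int V|\beta'|^2d\nu\,\le\,8\K_1\int|\nabla\beta'|^2d\nu+C_R\K_1\int|\beta'|^2d\nu.$$
Also $\nabla^2f\ge(\frac12-|S|)g$, and $\int|S||\beta'|^2d\nu\le C_R\varepsilon(1+a)^2$ by (\ref{L4}). So, if $\kappa_0$ is small in terms of $n$ and $R$, the left side of (\ref{bochner}) is at least
$$\frac38\int|\beta'|^2d\nu-C_R\,\varepsilon\,(1+a)^2.$$
By (\ref{beta}), the right side is at most $C\varepsilon^2+2\int|\nabla\zeta|^2|\beta|^2d\nu$. Young's inequality gives
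$$2|\nabla\zeta|^2\,\le\,CR^{-2}\zeta^{2-\frac2{n+2}}\,\le\,\tfrac18\zeta^2+CR^{-2n-4}.$$
Using (\ref{beta}) once more, we obtain for $\varepsilon\le1$
$$\int\zeta^2|\beta|^2d\nu\,\le\,\big(C_R\,\varepsilon+CR^{-2}\big)(1+a)^2.$$
Here $C$ does not depend on $R$, and $\zeta\ge2^{-n-2}$ on $B_{R/4}$. Choose first $R$, and then $\varepsilon_0$ and $\kappa_0$.
\end{proof}

\subsection{Counting the exceptional scales}

In the situation of Proposition \ref{poincare}, the density of $\nu_t$ is at least $c/\vol B_r$ on $B_r$. So (\ref{close}) and (\ref{moments}) give $a(r)\le C+C\delta(1+a(Rr))$. Thus there is $C_1=C_1(n)\ge1$ such that, for all $\delta\le c$,
\begin{equation}\label{contract}
a(r)\,\le\,\tfrac12a(Rr)+C_1.
\end{equation}
We fix $\delta=\delta(n)$ so small that (\ref{contract}) holds and that the last step of Section 4.3 applies. The constants in that step do not depend on $\delta$ or $R$. This choice fixes $R=2^{I/2}$, with $I$ an integer, and $\varepsilon_0$. We take $\kappa\le\kappa_0$.

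Let $r_j=2^{-j/2}$, and let $j_0$ be the first index with $r_{j_0}\le r_0$. For $j\ge j_0$ put $a_j=a(r_j)$. Call $j\ge j_0+I$ \emph{conical} if $\varepsilon(t)\le\varepsilon_0$ for some $t\in[r_j^2/2,r_j^2]$. Call it \emph{good} if it is conical and $a_{j-I}\le4C_1$.

\begin{lemm}\label{count}
All but at most $C\log(1/v)$ integers $j\ge0$ are good.
\end{lemm}
\begin{proof}
We have $j_0+I\le C\log(1/v)$. By (\ref{budget}), at most $C\log(1/v)$ of the remaining indices fail to be conical. Set
$$b_j=\log\max\{1,a_j/(3C_1)\}\ge0.$$
For $j_0\le j<j_0+I$, the bound $|\gamma|\le C/r_0$ gives $b_j\le C\log(1/v)$. For $j\ge j_0+I$ there are three cases.
\begin{itemize}
\item If $j$ is good, then $a_j\le3C_1$ by (\ref{contract}), so $b_j=0\le b_{j-I}$.
\item If $j$ is conical but not good, then (\ref{contract}) gives $\max\{a_j,3C_1\}\le\frac34a_{j-I}$, so $b_j\le b_{j-I}-\log\frac43$.
\item If $j$ is not conical, then $a_j\le Ca_{j-I}$ by volume doubling, so $b_j\le b_{j-I}+C$.
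\end{itemize}
Every partial sum of $\sum_{j\ge j_0+I}(b_j-b_{j-I})$ is at least $-\sum_{j_0\le j<j_0+I}b_j\ge-C\log(1/v)$. Hence the second case occurs at most $C\log(1/v)$ times.
\end{proof}

\subsection{Peak sections}

Let $E$ be the union of the intervals $[2^j,2^{j+1}]$ over those $j\ge0$ which are not good. Let $k\notin E$ be a positive multiple of $\ell$. Then $k=\lambda2^j$ with $\lambda\in[1,2)$ and $j$ good. Rescale as in the proof of Proposition \ref{poincare}, so that $r_j=1$. In the new metric,
$$\nabla\sigma^{k/\ell}=-i\lambda\gamma\otimes\sigma^{k/\ell}.$$
The estimates (\ref{mean}) and (\ref{hormander}) are scale invariant, so they hold with $\lambda$ in place of $k$.

Take $t$ and $w$ from Proposition \ref{poincare}, and put $\beta=\gamma-dw-t\,d^cf$ and $h=e^{-f}\vol B_1$. We have $h\le C$ everywhere and $h\ge c$ on $B_1$. Let $\chi$ be a cut-off function supported in $B_{R/4}$, equal to $1$ on $B_{R/8}$, with $|\nabla\chi|\le C/R$. Define
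\begin{equation}
s_0\,=\,\chi\,h^{\lambda t}\,e^{i\lambda w}\,\sigma^{k/\ell}.
\end{equation}
Since $df+i\,d^cf=2\partial f$, we find
$$\nabla s_0=\big(d\chi-\lambda\chi(2t\,\partial f+i\beta)\big)\otimes h^{\lambda t}e^{i\lambda w}\sigma^{k/\ell}.$$
The term $\partial f$ does not contribute to $\dbar s_0$. As $1\le2\lambda t\le4$, we have $h^{2\lambda t}\le Ch$. Since $j$ is good and $R\ge8/\delta$, (\ref{close}) gives
$$\|s_0\|^2\le C\vol B_1,\qquad\|\dbar s_0\|^2\le C\delta^2\vol B_1.$$
So the holomorphic section $s=\Pi s_0$ satisfies
\begin{equation}\label{error}
\|s\|^2\le C\vol B_1,\qquad\|s-s_0\|^2\le C\delta^2\vol B_1.
\end{equation}

On $B_1$ we have $|s_0|\ge c_0$ for some $c_0=c_0(n)>0$. We also have $|\nabla s|\le C$ there, by Lemma \ref{gradient} and volume doubling. If $|s|(x)\le c_0/2$, then $|s-s_0|\ge c_0/4$ on a ball $B_c$, and hence $\|s-s_0\|^2\ge c\vol B_1$. This contradicts (\ref{error}) when $\delta$ is small in terms of $n$. Therefore $|s|(x)\ge c_0/2$. In the original metric this gives
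$$\rho_k(x)\,\ge\,\frac{|s|^2(x)}{\|s\|^2}\,\ge\,\frac c{\vol B(x,r_j)}\,\ge\,\frac c{\vol B(x,k^{-1/2})},$$
which completes the proof of (\ref{twosided}).

If $E$ consists of $e$ intervals, then one of the numbers $\ell,4\ell,\dots,4^e\ell$ lies outside $E$, and it is at most $v^{-C}$. Since $\vol B(x,r)\le Cr^{2n}$, we obtain (\ref{poly}). Theorem \ref{main} is proved.

\begin{rema}\label{torus}
Let $L$ have degree one on the flat torus $\mathbb R^2/(\epsilon\mathbb Z\times\frac{2\pi}\epsilon\mathbb Z)$, so that $v$ is comparable to $\epsilon$. Let $y$ be the second coordinate, with a suitable origin. The basis of theta functions gives
$$\rho_k\,\le\,\frac{\sqrt k}{\epsilon\sqrt\pi}\Big(\sum_{j\in\mathbb Z}e^{-\frac k2(y-\frac{2\pi j}{k\epsilon})^2}\Big)^2.$$
At a point $x$ with $y=Y\ge1$, it follows that $\rho_k(x)\vol B(x,k^{-1/2})\le Ce^{-kY^2}$ for all $k\le\pi/(Y\epsilon)$. Fixing $Y$ large, we see that (\ref{twosided}) fails for all $k\le c/v$.
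\end{rema}

\section{Proofs of Theorems \ref{embed} and \ref{normal}}

\subsection{A common power of $L$}

Let $e\le C\log(1/v)$ be an integer which bounds the number of intervals in Theorem \ref{main} at every point. With $C$ as in that theorem, put
$$k_0=2^{4e+1}\,{\rm lcm}(1,2,\dots,\lfloor C/v\rfloor).$$
Since ${\rm lcm}(1,\dots,j)\le4^j$, this has the size claimed in Theorem \ref{embed}.

Fix $x$, with its $\ell$ and $E$, and let $k$ be a positive multiple of $k_0$. Each interval of $E$ meets at most four of the intervals $[2^j,2^{j+2}]$. So there is $j$ such that
$$\ell\le2^{-4e-1}k\le2^j\le k,\qquad[2^j,2^{j+2}]\cap E=\emptyset.$$
Put $a=\lceil2^j/\ell\rceil$. Every integer which is at least $a$ is a sum of integers in $[a,2a]$. Hence $k=m_1+\dots+m_p$, where each $m_i$ is a multiple of $\ell$ in $[2^j,2^{j+2}]$, and $p\le2^{4e+1}\le v^{-C}$.

Choose $s_i\in H^0(M,L^{m_i})$ with $\|s_i\|=1$ and $|s_i|^2(x)=\rho_{m_i}(x)\ge c\,m_i^n$. By the upper bound in (\ref{uniform}), $\sup|s_i|^2\le Cv^{-1}m_i^n$. The section $s_1\prod_{i\ge2}(s_i/\sup|s_i|)$ has $L^2$ norm at most $1$, so
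$$\rho_k(x)\,\ge\,c\,2^{jn}(cv)^p\,\ge\,\exp(-v^{-C})\,k^n.$$
This proves (\ref{uniform}).

\subsection{Effective embedding}

Assume now that $\vol M\le D$. Below, $A$ denotes constants computable from $n,v,D$. A packing argument gives ${\rm diam}\,M\le A$. Put $k_1=(n+1)k_0$, and let $z_0,\dots,z_N$ be an orthonormal basis of $H^0(M,L^{k_1})$. Then $N+1=\int\rho_{k_1}\le A$, and
\begin{equation}\label{basis}
A^{-1}\le\sum_a|z_a|^2\le A,\qquad|\nabla z_a|\le A.
\end{equation}
This gives the upper bound in (\ref{distance}). For the lower bound we use H\"ormander's Koszul complex argument \cite{Ho}. For the link between the partial $C^0$ estimate and effective finite generation, see also \cite{Li}.

\begin{lemm}\label{generate}
For $m\ge1$, every $s\in H^0(M,L^{mk_1})$ is a homogeneous polynomial of degree $m$ in $z_0,\dots,z_N$ whose coefficients have absolute sum at most $A^m\|s\|$.
\end{lemm}
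\begin{proof}
Let $\{s_a\}$ be an orthonormal basis of $H^0(M,L^{k_0})$. It has at most $A$ elements. We claim that for $j\ge n+2$, each $s\in H^0(M,L^{jk_0})$ can be written as
\begin{equation}\label{divide}
s=\sum_as_at_a,\qquad t_a\in H^0(M,L^{(j-1)k_0}),\quad\|t_a\|\le A\|s\|,
\end{equation}
with $A$ independent of $j$.

Introduce odd variables $e_a$ and the odd derivation $\iota=\sum s_a\,\partial/\partial e_a$, which anticommutes with $\dbar$. Let $\Theta=\rho_{k_0}^{-1}\sum s_a^*e_a$, where $s_a^*$ is the metric dual of $s_a$. Then $\iota\Theta=1$ and $|\Theta|+|\dbar\Theta|\le A$. The forms $h_p=\Theta(\dbar\Theta)^{p-1}s$, for $1\le p\le n+1$, have type $(0,p-1)$ and take values in copies of $L^{(j-p)k_0}$. They satisfy
$$\iota h_1=s,\qquad\iota h_{p+1}=\dbar h_p,\qquad\dbar h_{n+1}=0.$$
Put $u_{n+2}=0$, and solve $\dbar u_p=h_p+\iota u_{p+1}$ for $p=n+1,\dots,2$ in turn, using Lemma \ref{gap}. The right side is $\dbar$-closed by the previous equation and $\iota^2=0$, and $\|u_p\|\le A\|s\|$. Then $h_1+\iota u_2=\sum t_ae_a$ is holomorphic and gives (\ref{divide}).

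Now apply (\ref{divide}) repeatedly, from $j=m(n+1)$ down to $j=n+2$. Group the factors $s_a$ into products of $n+1$, and expand these products and the last factors in the basis $\{z_a\}$.
\end{proof}

Since $L^{mk_1}$ is very ample for large $m$, the lemma shows that $\Phi=[z_0:\dots:z_N]$ is an embedding.

Let $x\ne y$, $d=d(x,y)$ and $k=mk_1$. Choose $s\in H^0(M,L^k)$ with $\|s\|=1$ and $|s|^2(x)=\rho_k(x)$. Let $0\le\chi\le1$ be equal to $1$ on $B(x,d/3)$ and to $0$ on $B(y,d/3)$, with $|\nabla\chi|\le3/d$. Put $s'=\Pi(\chi s)$. Then $\|s'\|\le1$, and $\|s'-\chi s\|\le C/(d\sqrt k)$ by (\ref{hormander}). By Proposition \ref{known}(b) and (\ref{dominate}),
$$\int H(\tau/k,y,\cdot)^2\le Ak^n,\qquad\int_{M\setminus B(y,d/3)}H(\tau/k,y,\cdot)^2\le\frac{Ak^n}{kd^2},$$
and likewise at $x$. Apply the first inequality of (\ref{mean}) to $s'$ at $y$ and to $s'-s$ at $x$. This gives
$$|s'|(y)+|s'-s|(x)\,\le\,\frac{Ak^{n/2}}{d\sqrt k}.$$
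Take $m=\lceil A/d^2\rceil$ with $A$ large. By (\ref{uniform}), $|s'|(x)\ge\frac12\rho_k(x)^{1/2}$ and $|s'|(y)\le\frac14\rho_k(y)^{1/2}$. Construct $s''$ in the same way, with $x$ and $y$ interchanged. Then
$$|s'|(x)\,|s''|(y)-|s'|(y)\,|s''|(x)\,\ge\,A^{-1}.$$

Let $P',P''$ be the polynomials given by Lemma \ref{generate} for $s',s''$. Let $X,Y\in\mathbb C^{N+1}$ be the values of $(z_a)$ at $x,y$ in unit frames. The function
$$Y'\,\longmapsto\,P'(X)P''(Y')-P'(Y')P''(X)$$
vanishes on the line $\mathbb CX$, has modulus at least $A^{-1}$ at $Y$, and is $A^m$-Lipschitz on the ball of radius $|Y|$. So ${\rm dist}(Y,\mathbb CX)\ge A^{-m}$. With (\ref{basis}), this gives the lower bound in (\ref{distance}) and proves Theorem \ref{embed}.

\subsection{Normality of the limit}

Let $M_i$ converge to $Z$ as in Theorem \ref{normal}. Pass to a subsequence such that $N$ is constant, the maps $\Phi_i$ converge to $\Phi:Z\to\mathbb CP^N$, and the cycles $\Phi_i(M_i)$, which have bounded degree, converge. By (\ref{distance}), $\Phi$ is a homeomorphism onto the support $W$ of the limit cycle. This is a connected projective algebraic set of pure dimension $n$. It remains to show that $W$, with its reduced structure, is normal.

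Let $b$ be a holomorphic section of $\mathcal O(m)$, $m\ge1$, on the normalization of $W$. Write $b=P/Q$, where $P,Q$ are homogeneous polynomials and $Q$ vanishes on no component of $W$. Substituting the bases of $H^0(M_i,L_i^{k_1})$ gives sections $P_i,Q_i$, and a meromorphic section $b_i=P_i/Q_i$ of $L_i^{mk_1}$. The constants $A$ may now depend on $P$ and $Q$, but not on $i$ or on the index $j$ below.

Scale $P$ and $Q$ so that $\psi=\log|Q_i|^2\le-2$. We have $\Delta\psi\ge-A$. Integrating $\Delta\log(-\psi)$ gives $\|\nabla\log(-\psi)\|\le A$; to justify this, replace $|Q_i|^2$ by $|Q_i|^2+\epsilon$ and let $\epsilon\to0$. So
$$\chi_j=\max\big\{0,\min\{1,\,2-j^{-1}\log(-\psi)\}\big\}$$
satisfies $\|\nabla\chi_j\|\le A/j$. On its support, $|Q_i|$ is bounded below in terms of $j$. Since $b$ is bounded and $\Phi_i(M_i)\to W$, we can choose $i=i(j)\to\infty$ so that $|b_i|\le A$ on this support. Then $s_j=\Pi(\chi_jb_i)$ satisfies
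$$\|s_j\|\le A,\qquad\|s_j-\chi_jb_i\|\le A/j.$$

By Lemma \ref{generate}, the $s_j$ are polynomials of degree $m$ with bounded coefficients. A subsequence converges to a polynomial $\tilde P$. Fix $\eta>0$. On $\{|Q_i|>\eta\}$, the sections $s_j-b_i$ have uniformly bounded derivatives and tend to zero in $L^2$. Balls of a given radius have volume bounded below, so these sections tend to zero uniformly on $\{|Q_i|\ge2\eta\}$. Hence $b=\tilde P$ on the dense set $\{Q\ne0\}$.

Thus every section of $\mathcal O(m)$ on the normalization is a polynomial. For large $m$ these sections embed the normalization, so the normalization map is an isomorphism. Theorem \ref{normal} is proved.

\section{Application to the K\"ahler-Ricci flow}

We prove Corollary \ref{flow}. Let $\partial_tg=g-\Ric$ on a Fano manifold, with $\omega(t)\in2\pi c_1(M)$, and write $\omega-\Ric(\omega)=i\partial\dbar u$. The following bounds are known to hold uniformly in $t$. Here $A$ depends on $g(0)$.
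\begin{itemize}
\item $|\nabla u|+|\Delta u|\le A$, and $\vol B(x,r)\ge A^{-1}r^{2n}$ for $r\le1$ (Perelman; see \cite{ST}).
\item $\vol B(x,r)\le Ar^{2n}$ for all $r>0$ \cite{QZ12,CW13}.
\item The Sobolev constant of $g(t)$ is bounded \cite{Ye,QZ07}. Hence, by \cite{Gr}, the heat kernel of the fixed metric $g(t)$ satisfies $H(s,x,y)\le As^{-n}e^{-d(x,y)^2/5s}$ for $s\le1$.
\end{itemize}

\begin{lemm}
For all $t\ge0$ and $T\le1$, the metric $g(t)$ satisfies $\K_T\le A\sqrt T$.
\end{lemm}
\begin{proof}
If $n=1$, then $V\le A$. Let $n\ge2$ and $\eta=i\partial\dbar u=\frac12dd^cu$. For a cut-off function $\zeta$, Stokes' theorem gives
$$\int\zeta^2\eta\wedge\eta\wedge\omega^{n-2}=-\int\zeta\,d\zeta\wedge d^cu\wedge\eta\wedge\omega^{n-2}.$$
The form $\eta\wedge\eta\wedge\omega^{n-2}$ is a positive constant times $\big(({\rm tr}_\omega\eta)^2-|\eta|^2\big)\omega^n$. So Perelman's bounds imply
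$$\int\zeta^2|\eta|^2\,\le\,A\int(\zeta^2+|\nabla\zeta|^2).$$
Since $V\le|\eta|$, the upper volume bound and the Cauchy-Schwarz inequality give $\int_{B(x,r)}V\le Ar^{2n-1}$ for all $r>0$. Summing over dyadic annuli with the heat kernel bound, we get $\int H(s,x,\cdot)V\le As^{-1/2}$. Now integrate in $s$.
\end{proof}

Related integral bounds for the Ricci curvature along the flow appear in \cite{TQZ}. By the lemma, there is an integer $a$, independent of $t$, such that $(M,K_M^{-a},a\omega(t))$ satisfies $\K_1\le\kappa$. Its volume is constant, and its unit balls have volume bounded below. Corollary \ref{flow} now follows from Theorems \ref{embed} and \ref{normal}.

\end{document}
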